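# The Round Complexity of Tolerant Junta Testing and Agnostically Learning Conjunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Patel and Servedio showed that adaptivity lowers the cost of tolerantly testing $k$-juntas from $2^{\tilde\Theta(\sqrt k)}$ to $2^{\tilde O(k^{1/3})}$ queries, and they linked this problem to agnostically learning conjunctions. At constant gap, no superpolynomial lower bound was known even for two-round testers. We prove exponential lower bounds for both problems for every constant number of rounds.

- For all constants $0<\varepsilon_1<\varepsilon_2<1/2$ and $r$, an $r$-round tolerant $k$-junta tester needs $2^{\tilde\Omega(k^{1/(4r-2)})}$ queries. A polynomial-query tester needs $\Omega(\log k/\log\log k)$ rounds.
- For distinguishing "close to a $k$-junta" from "far from every $k^{1+\alpha}$-junta" we find the exact threshold. With $r\ge2$ rounds, $\mathrm{poly}(k)$ queries suffice if $\alpha>1/(r-1)$, and $2^{k^{\Omega(1)}}$ are necessary if $\alpha<1/(r-1)$. So for every $r$ there is an $\alpha$ at which round $r+1$ gives an exponential saving.
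- For every constant $r$, an $r$-round statistical query algorithm needs complexity $2^{n^{\Omega(1)}}$ to agnostically learn conjunctions, even weakly. Polynomial complexity requires $\Omega(\log\log n)$ rounds.

The complexity of both problems with unrestricted adaptivity remains open.

## 1 Introduction

> All visible objects, man, are but as pasteboard masks.
> — Herman Melville, *Moby-Dick*

Noise changes the character of simple problems. Testing whether a function is a $k$-junta takes $\mathrm{poly}(k)$ queries, all of which can be asked at once [FKRSS04]. The *tolerant* problem asks whether the function is $\varepsilon_1$-close to a $k$-junta or $\varepsilon_2$-far from all of them. For a constant gap, its non-adaptive complexity is $2^{\tilde\Theta(\sqrt k)}$ [CDLNS24, NP24]. Chen, Patel and Servedio [CPS25] brought this down to $2^{\tilde O(k^{1/3})}$ with adaptive queries. They were guided by an analogy with agnostically learning conjunctions, for which they and [DKR25] obtained time $2^{\tilde O(n^{1/3})}$.

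Much less is known about the limits of adaptivity. The best lower bound for adaptive testers is $k^{\Omega(\log(1/(\varepsilon_2-\varepsilon_1)))}$ [CP23, TY26], which is polynomial at constant gap. Tal and Yuan [TY26] point out that even for $(\varepsilon_1,\varepsilon_2)=(0.01,0.49)$ no superpolynomial bound is known. The exponential lower bounds of [PRW22, CDLNS24, NP24] apply only to non-adaptive testers, so it was possible that a second round makes the problem easy.

Polynomial algorithms are known for a relaxed problem, in which the far case is far from all $k'$-juntas for some $k'>k$. For gap $\varepsilon$, De, Mossel and Neeman [DMN19] achieve $k'=O(k^2/\varepsilon^2)$, and Iyer, Tal and Whitmeyer [ITW21] achieve $k'=O(k/\varepsilon^2)$.

**Our work.** We show that no constant number of rounds makes either tolerant junta testing or agnostic conjunction learning easy. For the relaxed testing problem we determine exactly what each round buys.

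### 1.1 Our results: Exponential lower bounds and a sharp round hierarchy

The models are defined in Section 3. We begin with learning.

**Theorem 1.** *Fix $\eta\in(0,1/2)$. Let $n$ be sufficiently large, let $1\le r\le\frac1{10}\log\log n$, and put $s=n^{10^{-r-2}}$. Consider an $r$-round statistical query algorithm making at most $2^s$ queries of tolerance $2^{-s}$. There is a distribution on $\{0,1\}^n\times\{\pm1\}$, on which some conjunction has error at most $\eta$, such that with probability at least $2/3$ the algorithm's hypothesis has error more than $1/2-2^{-s}$.*

Our next result is an algorithm, and it serves as the benchmark for the main lower bound.

**Theorem 2.** *Let $r\ge2$, $\varepsilon=\varepsilon_2-\varepsilon_1>0$ and $k'\ge Cr^2k^{1+1/(r-1)}/\varepsilon^2$, for an absolute constant $C$. There is an $r$-round algorithm making $\mathrm{poly}(k,r,1/\varepsilon)$ queries that distinguishes functions $\varepsilon_1$-close to a $k$-junta from functions $\varepsilon_2$-far from every $k'$-junta.*

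The main theorem shows that the exponent $1+1/(r-1)$ cannot be lowered, even with exponentially many queries and the widest constant gap.

**Theorem 3.** *There are absolute constants $c,C>0$ such that the following holds. Let $r\ge1$, $2\le k\le k'$ and $\varepsilon\in(0,1/4]$, and put*
$$\Lambda=\frac{\varepsilon}{r\sqrt{\log k'}}\left(\frac{k}{(k'/k)^{r-1}}\right)^{1/(4r-2)}.$$
*If $\Lambda\ge C\log k'$, then every $r$-round algorithm that distinguishes functions $\varepsilon$-close to a $k$-junta from functions $(\frac12-\varepsilon)$-far from every $k'$-junta makes at least $2^{c\Lambda}$ queries. This holds for functions of at most $3k'$ variables.*

Substituting parameters in Theorems 2 and 3 gives the following.

**Corollary 4.** *Fix any constants $0<\varepsilon_1<\varepsilon_2<1/2$.*

1. *For constant $r$, tolerant $k$-junta testing (the case $k'=k$) in $r$ rounds needs $2^{\Omega(k^{1/(4r-2)}/\sqrt{\log k})}$ queries. With $\mathrm{poly}(k)$ queries it needs $\Omega(\log k/\log\log k)$ rounds.*
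2. *Let $k'=\lceil k^{1+\alpha}\rceil$ for a constant $\alpha\ge0$. For constant $r\ge 2$, the $r$-round query complexity is $\mathrm{poly}(k)$ if $\alpha>1/(r-1)$ and at least $2^{k^{\Omega(1)}}$ if $\alpha<1/(r-1)$. For $r=1$ it is at least $2^{\tilde\Omega(\sqrt k)}$ for every $\alpha$.*
3. *For $k'=\lceil k\log^3k\rceil$, $\Theta(\log k/\log\log k)$ rounds are necessary and sufficient for $\mathrm{poly}(k)$ queries.*

### 1.2 Discussion

**Remark 5 (What is left open).** We do not prove a superpolynomial lower bound for testers with unrestricted adaptivity, and we do not improve the upper bounds of [CPS25]. Our argument also applies to the relaxed problem, which adaptive testers solve with polynomially many queries. An unrestricted lower bound would therefore need a different construction.

**Remark 6 (Hierarchies).** Canonne and Gur [CG18] proved round hierarchies for a specially built property of functions and for cycle-freeness of bounded-degree graphs. Corollary 4(2) gives an exponential hierarchy for a standard problem about Boolean functions: any $\alpha\in(1/r,1/(r-1))$ separates $r$ rounds from $r+1$. It also shows that the junta size $k^2$ of [DMN19] has the best exponent possible in two rounds. For $r=1$, Theorem 3 matches the upper bound of [NP24] up to logarithmic factors in the exponent, for every constant pair $(\varepsilon_1,\varepsilon_2)$.

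**Remark 7 (Quantum testers).** For constants with $4\varepsilon_1<\varepsilon_2$, Bao et al. [BLYYZ25] give a non-adaptive quantum tester making $O(k\log k)$ queries. So at constant gap, one quantum round is exponentially stronger than any constant number of classical rounds. Tal and Yuan [TY26] ask for an exponential advantage, and for an advantage at constant gap. We obtain both against classical testers with boundedly many rounds.

**Remark 8 (Earlier ideas that we use).** Hiding the answer behind a random set of "control" variables comes from [PRW22, CDLNS24, NP24]. Lemma 9 is a version of the dual polynomial for OR [Špa08]. Lower bounds for one-round statistical query and locally private learning appear in [DF20, ENP22], and Lemma 10 uses the pairwise correlation method of [FGRVX17]. Revealing one layer per round is familiar from submodular optimization [BS18]. Theorem 2 schedules the normalized-influence idea of [ITW21], also used in [CPS25], into few rounds. The new step is to hide the control variables themselves, in a way that can be iterated.

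## 2 Technical Overview

Both problems concern a random set $S\subseteq[n]$ and a large hidden set $Y$ that $S$ usually avoids. In learning, $S$ is a positive example and $Y$ is the target conjunction. In testing, $S$ is a spectral sample and $Y$ is the set of irrelevant variables. We generate $S$ from a random vector $\xi\ge0$ of *rates*, where a larger $\xi_i$ makes $i$ more likely to be in $S$.

### 2.1 Overview for agnostically learning conjunctions

The rate vector is a sum of independent *levels* at decreasing scales. Each level has a secret *key* and usually equals a *mask*, a vector that vanishes on a set determined by the key. The set $Y$ is where all masks vanish. A final level puts rate either zero or a small positive amount on every coordinate, according to a secret bit.

With small probability a level takes much larger values, chosen so that its low-degree moments do not depend on its key. A query that does not know the key of level $a$ sees deeper levels only through their low-degree moments. So each round uncovers at most one key.

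### 2.2 Overview for tolerant junta testing

We take $f$ to be the sign of a Gaussian process whose covariance at difference $z$ is essentially $\mathbb E\,e^{-\langle\xi,z\rangle}$. This is a product over levels. A difference $z$ that is short for the scale of a level sees only that level's low-degree moments. A long difference has negligible covariance, unless it was chosen to avoid the level's mask. We space the scales so that a difference long enough to probe level $a+1$ is already long for level $a$.

Two choices give the sharp threshold. First, a mask is a short sum of neighborhoods in a fixed expander. Its key is then short enough to hide, yet the mask is hard to avoid. Second, all the large values of a level are switched on together. This makes the cost of hiding a key independent of how sparse the mask is. Consecutive scales then differ by $k'/k$ times lower-order factors, which is exactly the progress that the algorithm of Theorem 2 makes in one round.

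## 3 Preliminaries

Logarithms are in base 2. We identify strings in $\{0,1\}^n$ with subsets of $[n]$.

### 3.1 Rounds

An $r$-round algorithm asks $r$ batches of queries. Each batch may depend on the algorithm's coins and on the answers to earlier batches. Testers must be correct with probability at least $2/3$.

A statistical query of tolerance $\tau$ to a distribution $\mathcal D$ on labeled examples is a function $\phi:\{0,1\}^n\times\{\pm1\}\to[-1,1]$. The oracle may return any number within $\tau$ of $\mathbb E_{\mathcal D}\phi$.

### 3.2 Fourier basics and junta correlation

For $f:\{0,1\}^n\to\{\pm1\}$, the *spectral sample* is the random set $S$ with $\Pr[S=T]=\hat f(T)^2$. Let $f_U(x)=\mathbb E[f\mid x_U]$. The distance from $f$ to the nearest junta on $U$ is $(1-\mathbb E|f_U|)/2$. For $U\subseteq V$,
$$0\le \mathbb E|f_V|-\mathbb E|f_U|\le\|f_V-f_U\|_2=\Pr[S\subseteq V,\ S\not\subseteq U]^{1/2}.\tag{1}$$

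### 3.3 Hiding one bit

We use two elementary estimates. For $1\le\ell\le D$,
$$\prod_{m\le D,\ m\ne\ell}\frac{m^2}{|m^2-\ell^2|}=\frac{2(D!)^2}{(D-\ell)!\,(D+\ell)!}\le2.\tag{2}$$
If $P_d$ is the degree-$d$ Taylor polynomial of $e^{-x}$ at zero, then
$$|e^{-x}-P_d(x)|\le x^{d+1}/(d+1)!\le2^{-d-1}\qquad\text{for }0\le x\le d/6.\tag{3}$$

**Lemma 9.** *Let $d\ge1$, $\gamma\in(0,1)$ and $T=4d^2/\gamma$. There are $\gamma'\le\gamma$ and distributions $\pi_0',\pi_1'$ on $[1,T]$ such that the two distributions $\pi_b=(1-\gamma')\delta_b+\gamma'\pi_b'$, $b\in\{0,1\}$, have the same first $d$ moments.*

*Proof.* Put $t_\ell=4\ell^2/\gamma$ for $1\le\ell\le d$. By Lagrange interpolation, every polynomial $p$ of degree at most $d$ satisfies
$$p(1)=\alpha_0p(0)+\sum_\ell\alpha_\ell p(t_\ell).$$
Here $\alpha_0=\prod_\ell(1-1/t_\ell)\in(0,1)$. By (2), $|\alpha_\ell|\le2/t_\ell$ for $\ell\geq1$, so $\sum_{\ell\ge1}|\alpha_\ell|\le\gamma$.

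Write $\alpha^\pm$ for positive and negative parts. The measures $\alpha_0\delta_0+\sum\alpha_\ell^+\delta_{t_\ell}$ and $\delta_1+\sum\alpha_\ell^-\delta_{t_\ell}$ have the same moments of orders $0,\dots,d$. In particular they have the same mass $Z\ge1$. Divide by $Z$ to get $\pi_0$ and $\pi_1$, and take $1-\gamma'=\alpha_0/Z$. Then $\gamma'=\sum_{\ell\ge1}\alpha_\ell^+/Z\le\gamma$ and $\pi_1(\{1\})=1/Z\ge1-\gamma'$. ∎

We call a draw from $\pi_b$ *plain* if it comes from the component $\delta_b$.

## 4 Agnostically learning conjunctions

### 4.1 Setup for the hard distribution

Put
$$R=r+1,\qquad u=\lfloor n^{1/(30\cdot10^r)}\rfloor,\qquad d=\lfloor u^{0.4}\rfloor.$$
Since $10^r\le(\log n)^{1/3}$, the number $u$ exceeds every fixed power of $\log n$. So for large $n$,
$$u\ge16Rd^2/\eta,\qquad u\ge3^R\ln(1/\eta),\qquad s\le(u+1)^{0.3}=o(d).$$

Let $c_{R+1}=u$, and for $a\le R$ let $c_a=c_{a+1}^{10}$ and $B_a=c_a^2$. We use the $n_0=\prod_aB_a\le n$ coordinates $i=(i_1,\dots,i_R)\in[B_1]\times\dots\times[B_R]$. All other coordinates are always zero.

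The key of level $a\le R$ is a uniformly random $h_a\in\{0,1\}^{B_a}$. Given the keys and a bit $b$, an example is generated as follows, with all draws independent.

1. For $a\le R$ and $e\in[B_a]$, draw $t_{a,e}\sim\pi_{h_{a,e}}$, using Lemma 9 with $d$ and $\gamma=\eta/(2RB_a)$. Put $\xi_a(i)=2c_at_{a,i_a}/n_0$.
2. Draw $t\sim\pi_b$, using Lemma 9 with $d$ and $\gamma=\eta/2$. Put $\xi_{R+1}(i)=ut/n_0$ for all $i$.
3. Draw independent Poisson variables with means $\sum_a\xi_a(i)$. Set $x_i=1$ if the $i$th is nonzero.

The distribution $\mathcal D$ picks a uniform label. It uses $b=0$ for label $+1$ and $b=1$ for label $-1$.

Let $Y=\{i:h_{a,i_a}=0\text{ for all }a\}$. With probability $1-o(1)$ over the keys, $|Y|\ge3^{-R}n_0$. In that case the conjunction $\bigwedge_{i\in Y}\neg x_i$ has error at most $\eta$. Indeed, a positive example satisfies it whenever all draws are plain, which has probability at least $1-\eta$. A negative example satisfies it with probability at most $e^{-u|Y|/n_0}\le\eta$.

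Our parameters give $\xi_j(i)\le c_j^4/n_0$ for every level $j$. Therefore
$$\sum_{j>a}\xi_j(i)\le\Theta_a/n_0,\qquad\text{where }\Theta_a=2c_{a+1}^4\text{ satisfies }\Theta_a^2\le c_a.\tag{4}$$

### 4.2 Analysis of one query

Let $\phi$ be a $[-1,1]$-valued function on $\mathbb N^{n_0}$. Let $\Phi(\lambda)$ be its expectation on independent Poisson variables with mean vector $\lambda\ge0$.

**Lemma 10.** *Split $[n_0]$ into $B\ge c^2$ equal blocks, where $c\ge1$, and fix a set $I$ of blocks. For $\sigma\in\{\pm1\}^I$, let $v_\sigma$ equal $\sigma_ec/n_0$ on block $e\in I$ and zero elsewhere. Let $\lambda\ge c/n_0$ coordinatewise. Let $\zeta,\zeta^*$ be random vectors in $[0,\Theta/n_0]^{n_0}$, with $\Theta^2\le c$, whose moments agree up to degree $d$. Then, for uniform $\sigma$,*
$$\mathbb E_\sigma\big|\mathbb E\,\Phi(\lambda+v_\sigma+\zeta)-\mathbb E\,\Phi(\lambda+v_\sigma+\zeta^*)\big|=O(2^{-d/2}).$$

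*Proof.* We work in $L^2$ of the Poisson law with mean $\lambda$. Let $\mathcal L_w$ be the likelihood ratio of mean $\lambda+w$ to mean $\lambda$. A direct computation gives
$$\langle\mathcal L_w,\mathcal L_{w'}\rangle=e^{[w,w']},\qquad\text{where }[w,w']=\sum_iw_iw_i'/\lambda_i.$$

Let $\omega$ be the law of $\zeta$ minus the law of $\zeta^*$, and put $\psi_\sigma=\int\mathcal L_{v_\sigma+w}\,d\omega(w)$. The quantity to be bounded is $\mathbb E_\sigma|\langle\phi,\psi_\sigma\rangle|$. Writing each absolute value as a sign and applying Cauchy–Schwarz, its square is at most $\mathbb E_{\sigma,\sigma'}|\langle\psi_\sigma,\psi_{\sigma'}\rangle|$.

We have
$$\langle\psi_\sigma,\psi_{\sigma'}\rangle=\iint e^X\,d\omega(w)\,d\omega(w'),\qquad X=[v_\sigma+w,\ v_{\sigma'}+w'].$$
Since $X$ is affine in $w$, the Taylor terms of $e^X$ of degree at most $d$ integrate to zero. The remainder is at most $|X|^{d+1}e^{|X|}/(d+1)!\le2^{-d-1}e^{3|X|}$.

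Fix $w$ and $w'$. Then $0\le[w,w']\le\Theta^2/c\le1$. Each of $[v_\sigma,v_{\sigma'}]$, $[v_\sigma,w']$ and $[w,v_{\sigma'}]$ is a sum of at most $B$ independent signs with coefficients at most $c/B$. Each is therefore subgaussian with variance proxy at most $c^2/B\le1$. By Hölder's inequality, $\mathbb E_{\sigma,\sigma'}e^{3|X|}=O(1)$. As $|\omega|$ has mass at most 2, the lemma follows. ∎

For $1\le a\le R$, let $\mathcal D^{(a)}$ be $\mathcal D$ with $h_{a+1},\dots,h_R$ replaced by zero vectors and with $b=0$ for both labels. It depends only on $h_1,\dots,h_a$, and its label is independent of its example.

**Lemma 11.** *If the query $\phi$ depends only on $h_1,\dots,h_{a-1}$, then $\mathbb E_{\mathrm{keys}}|\mathbb E_{\mathcal D}\phi-\mathbb E_{\mathcal D^{(a)}}\phi|=O(2^{-d/2})$.*

*Proof.* Treat each label separately. By Jensen's inequality we may condition on the following:

- all keys other than $h_a$;
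- the vectors $\xi_1,\dots,\xi_{a-1}$;
- the set $I$ of indices $e$ whose draw $t_{a,e}$ is plain;
- the values $h_{a,e}$ and $t_{a,e}$ for $e\notin I$.

The signs $\sigma_e=2h_{a,e}-1$, for $e\in I$, remain uniform. Since $t_{a,e}\ge1$ for $e\notin I$, we can write $\xi_1+\dots+\xi_a=\lambda+v_\sigma$ as in Lemma 10, with $c=c_a$.

The vector $\sum_{j>a}\xi_j$ is linear in independent scalars whose first $d$ moments do not depend on the keys or on $b$. So its moments up to degree $d$ agree under $\mathcal D$ and $\mathcal D^{(a)}$. Now apply (4) and Lemma 10. ∎

### 4.3 Proof of Theorem 1

Fix the algorithm's coins and answer each query $\phi$ of round $a$ with $\mathbb E_{\mathcal D^{(a)}}\phi$. By induction, the queries of round $a$ depend only on $h_1,\dots,h_{a-1}$. The output hypothesis $g$ depends only on $h_1,\dots,h_r$. Regard $\phi(x,y)=yg(x)$ as a query of round $R$. Its expectation under $\mathcal D^{(R)}$ is zero.

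By Lemma 11 and Markov's inequality, all these values are within $2^{-s}$ of the true ones, except with probability $O(2^{2s-d/2})=o(1)$. On that event every answer is legal and $g$ has error at least $1/2-2^{-s-1}$. Off that event, the oracle switches to exact answers at the first illegal one. Averaging over the coins and keys gives a fixed $\mathcal D$ as required. ∎

## 5 Warm-Up: An $r$-Round Tester for the Relaxed Problem

### 5.1 The algorithm

Set
$$\delta=\varepsilon/4,\qquad M=\lceil3rk^{1+1/(r-1)}/\delta^2\rceil,\qquad D=rM,\qquad\theta=\frac{\delta^4}{1000D^2},\qquad N=\lceil100D^2/\theta^2\rceil.$$
We may assume $k'\ge D$.

Assign each variable independently to one of $N$ uniformly random buckets. Let $\bar S$ be the set of buckets met by the spectral sample $S$. For a set $A$ of buckets and a bucket $e\notin A$, define the normalized influence
$$\nu_A(e)=\mathbb E\left[\frac{\mathbf 1[e\in\bar S]}{|\bar S\setminus A|}\right],$$
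with $0/0=0$. These numbers sum to at most 1.

They can be estimated non-adaptively once $A$ is known. Draw $\rho\in[0,1]$ and $x$ uniformly. Obtain $x'$ from $x$ by rerandomizing each bucket outside $A\cup\{e\}$ with probability $1-\rho$. Obtain $x''$ from $x'$ by rerandomizing bucket $e$. Then
$$\mathbb E[f(x)(f(x')-f(x''))]=\mathbb E\Big[\mathbf 1[e\in\bar S]\int_0^1\rho^{|\bar S\setminus A|-1}d\rho\Big]=\nu_A(e).$$

**Algorithm.** Start with $A_0=\emptyset$.

1. In round $a=1,\dots,r-1$, estimate every $\nu_{A_{a-1}}(e)$ to within $1/M$. Form $A_a$ by adding to $A_{a-1}$ all buckets whose estimate is at least $2/M$.
2. Let $V$ be the union of the buckets in $A_{r-1}$. In round $r$, estimate $\mathbb E|f_V|$ to within $\delta$. Accept if the estimate is at least $1-\varepsilon_1-\varepsilon_2$.

### 5.2 Proof of Theorem 2

**Efficiency.** Step 1 takes $O(NM^2\log(rN))$ queries per round. Step 2 takes $O(\delta^{-2})$ random settings of $x_V$, each with $O(\delta^{-2})$ random completions. With probability $0.9$ all estimates are accurate, and we assume so. Each round then adds at most $M$ buckets, so $|A_{r-1}|\le D$.

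**Completeness.** Suppose $|U|\le k$ and $\mathbb E|f_U|\ge1-2\varepsilon_1$. Put $s_a=|\bar S\setminus A_a|$. The set $U$ meets at most $k$ buckets, and each one outside $A_a$ has $\nu_{A_{a-1}}(e)\le3/M$. Hence
$$\mathbb E\big[\mathbf 1[S\subseteq U]\,s_a/s_{a-1}\big]\le3k/M.$$
If $S\subseteq U$ and $S\not\subseteq V$, then $s_0\le k$ and $s_{r-1}\ge1$. So some ratio $s_a/s_{a-1}$ is at least $k^{-1/(r-1)}$. By Markov's inequality,
$$\Pr[S\subseteq U,\ S\not\subseteq V]\le3rk^{1+1/(r-1)}/M\le\delta^2.$$
By (1), $\mathbb E|f_V|\ge\mathbb E|f_{U\cap V}|\ge1-2\varepsilon_1-\delta$, and the algorithm accepts.

**Soundness.** Let $I_i=\Pr[i\in S,\ |S|\le D]$, so $\sum_iI_i\le D$. Let $H=\{i:I_i\ge\theta\}$, so $|H|\le D/\theta$. Let $w_e$ be the sum of $I_i$ over the variables $i\notin H$ in bucket $e$. Each of the following holds with probability at least $0.99$ over the buckets.

- No bucket contains two elements of $H$.
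- $\Pr[|S|>D,\ |\bar S|\le D]\le\delta^2/2$. Indeed, $D+1$ given variables have a collision with probability at most $2D^2/N$.
- $\sum_ew_e^2\le200\theta D$. Indeed, the expectation is at most $\theta D+D^2/N\le2\theta D$.

Given these, Cauchy–Schwarz yields
$$\Pr[S\subseteq V,\ S\not\subseteq H]\le\delta^2/2+\sqrt{D\cdot200\theta D}\le\delta^2.$$
Also $|V\cap H|\le D\le k'$. If $f$ is $\varepsilon_2$-far from all $k'$-juntas, then (1) gives $\mathbb E|f_V|\le1-2\varepsilon_2+\delta$, and the algorithm rejects. ∎

## 6 A Matching Lower Bound for $r$-Round Testers

### 6.1 Hiding a vector

The number of gadget coordinates, $B$ below, does not appear in the bound on $\|v\|_1$. This is what makes the threshold sharp. The proof uses the insensitivity of Laplace noise to shifts, as in [DMNS06].

**Lemma 12.** *Let $L\ge30$ be an integer, $B\le e^L$ and $\gamma\in(0,1)$. For each $h\in\mathbb R_{\ge0}^B$ with $\|h\|_1\le L$ there is a distribution $\Pi_h$ on $\mathbb R^B_{\ge0}$ with these properties.*

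1. *A draw $t\sim\Pi_h$ equals $h$ with probability at least $1-\gamma$, and always $t\ge h$.*
2. *If $v\ge0$ and $\|v\|_1\le\gamma/(700L^3)$, then $|\mathbb E_{\Pi_h}e^{-\langle t,v\rangle}-\mathbb E_{\Pi_0}e^{-\langle t,v\rangle}|\le2^{-L/2}$.*

*Proof.* Put $s_\ell=7L\ell^2/\gamma$ for $1\le\ell\le L+1$. By interpolation and (2), there are numbers $|\alpha_\ell|\le2$ such that $p(0)=\sum_\ell\alpha_\ell p(s_\ell)$ for all $p$ of degree at most $L$.

Let $w\in\mathbb R^B$ have independent coordinates with density $\frac12e^{-|x-2L|}$. Let $F_{\ell,h}$ be the law of $h+s_\ell w$. The density of $F_{\ell,h}$ with respect to $F_{\ell,0}$ lies between $e^{-L/s_\ell}$ and $e^{L/s_\ell}$, so it is within $2L/s_\ell$ of 1. With $\beta_\ell=4L/s_\ell$, the measure
$$\mu_h=\sum_\ell\big(\beta_\ell F_{\ell,0}-\alpha_\ell(F_{\ell,h}-F_{\ell,0})\big)$$
is therefore nonnegative. Its mass is $\beta=\sum_\ell\beta_\ell\le\gamma$.

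Write $t^+$ for the coordinatewise maximum of $t$ and $L$. Let $\mu_h^+$ be the image of $\mu_h$ under $t\mapsto t^+$, and define $\Pi_h=(\delta_h+\mu_h^+)/(1+\beta)$. Property 1 is immediate.

For property 2, let $g(t)=e^{-\langle t,v\rangle}$. Then
$$(1+\beta)\,\mathbb E_{\Pi_h}g=\mathbb E_w\Big[g(h)-\sum_\ell\alpha_\ell\,g\big((h+s_\ell w)^+\big)\Big]+\sum_\ell(\alpha_\ell+\beta_\ell)\,\mathbb E_w\,g\big((s_\ell w)^+\big).$$
The last sum does not depend on $h$. It remains to bound the first term.

If $w\in[1,4L]^B$, the clipping has no effect, and the bracket equals $g(h)\big(1-\sum_\ell\alpha_\ell e^{-s_\ell\langle w,v\rangle}\big)$. Here $0\le s_\ell\langle w,v\rangle\le L/6$. Replacing $e^{-x}$ by $P_L(x)$ makes the bracket vanish, so by (3) it is at most $(L+1)2^{-L}$ in absolute value.

The event $w\notin[1,4L]^B$ has probability at most $Be^{1-2L}\le e^{1-L}$, and there the bracket is at most $2L+3$ in absolute value. Finally, $2\big((L+1)2^{-L}+(2L+3)e^{1-L}\big)\le2^{-L/2}$ for $L\ge30$. ∎

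### 6.2 Parameters and masks

Put
$$\Gamma=k'/k,\qquad n=2k',\qquad m=\lfloor k/2\rfloor,\qquad\eta=\varepsilon^2/2^{14},\qquad\gamma=\eta/r,\qquad J=\lceil\log n\rceil+1,$$
$$A=2^{23}r^2J/\eta,\qquad L=\big\lfloor A^{-1/2}(k/\Gamma^{r-1})^{1/(4r-2)}\big\rfloor,\qquad G=\lceil25r\Gamma L\rceil,\qquad B=16JG.$$
Then $L=\Theta(\Lambda)$. The hypothesis $\Lambda\ge C\log k'$ gives $r,1/\varepsilon\le\sqrt k$ and $\log k'\le\sqrt k/C$. It also makes $L$ at least a large constant times $\log k'$. In particular, $L\ge30$, $B\le e^L$ and $\ln(1/\eta)\le8J$.

With $\varrho=2^{18}GJL^3/\gamma$, define the scales and lengths
$$\theta_a=\varrho^{1-a},\qquad Z_a=256G/\theta_a\quad(1\le a\le r),\qquad\theta_{r+1}=\frac{\eta}{24LZ_r}.$$
We have $G\le26r\Gamma L$ and $\varrho\le A\Gamma L^4$. Also $A^rL^{4r-2}\le k/\Gamma^{r-1}$, because $r\le(4r-2)/2$. Therefore
$$\frac{4\ln(1/\eta)}{\theta_{r+1}}\le A\Gamma L^2\varrho^{r-1}\le A^r\Gamma^rL^{4r-2}\le k'.\tag{5}$$

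Fix $J$-element sets $N(1),\dots,N(n)\subseteq[B]$ such that any $G$ of them cover at least $JG/2$ points. To see that they exist, split $[B]$ into $J$ parts of size $16G$, and let each $N(i)$ contain one random point from each part. Among $G$ given sets, each of the $JG$ choices repeats an earlier one with conditional probability at most $1/16$. At least half are repeats with probability at most $2^{JG}16^{-JG/2}=2^{-JG}$. A union bound over at most $n^G$ choices finishes the argument.

A *key* $h\in\mathbb Z_{\ge0}^B$ is the histogram of $L$ independent uniform points of $[B]$. Its *mask* is $M_h(i)=\sum_{e\in N(i)}h_e$. We say that $z\subseteq[n]$ *escapes* $h$ if
$$|z|\ge G\qquad\text{and}\qquad\sum_{i\in z}M_h(i)<\frac{L|z|}{256G}.$$

**Lemma 13.** *For each $i$, $\Pr[M_h(i)>0]\le L/(16G)$. For each $z$, $\Pr[z\text{ escapes }h]\le2e^{-L/256}$.*

*Proof.* The first claim is a union bound. For the second, take $\lfloor|z|/G\rfloor\ge|z|/(2G)$ disjoint groups of size $G$ inside $z$. The sets $N(i)$ of one group cover at least a $1/32$ fraction of $[B]$. By a Chernoff bound, the group contributes at least $L/64$ to the sum, except with probability $e^{-L/256}$. By Markov's inequality, at least half of the groups do so, except with probability $2e^{-L/256}$. ∎

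### 6.3 The hard distributions

Draw independent keys $h_1,\dots,h_r$, and let $b\in\{0,1\}$. Let $t_1=h_1$, and for $2\le a\le r$ let $t_a\sim\Pi_{h_a}$. Let $t_{r+1}\sim\pi_b$, using Lemma 9 with $d=L$ and error parameter $\eta$. For $z\subseteq[n]$ define
$$\kappa_a(z)=\mathbb E\exp\Big(-\theta_a\sum_{i\in z}\sum_{e\in N(i)}t_{a,e}\Big)\quad(a\le r),\qquad\kappa_{r+1}(z)=\mathbb E\,e^{-\theta_{r+1}t_{r+1}|z|},$$
where the expectations are over the $t_a$ only. Put $\kappa=\prod_{a=1}^{r+1}\kappa_a$.

The matrix $\kappa(x\oplus x')$ is a mixture of tensor products of matrices $\left(\begin{smallmatrix}1&\rho\\\rho&1\end{smallmatrix}\right)$ with $\rho\in[0,1]$. Hence it is positive semidefinite. On the domain $\{0,1\}^m\times\{0,1\}^n$, define
$$K\big((y,x),(y',x')\big)=\mathbf 1[y=y']\big((1-\eta)\kappa(x\oplus x')+\eta\,\mathbf 1[x=x']\big).$$
This kernel has unit diagonal and satisfies $K\succeq\eta I$.

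Let $f$ be the sign of a centered Gaussian process with covariance $K$. The "yes" distribution uses $b=0$ and the "no" distribution uses $b=1$. Recall that the signs of two standard Gaussians with correlation $\rho$ differ with probability $\arccos(\rho)/\pi$.

**Lemma 14.** *With probability at least $0.98$, a yes function is $\varepsilon$-close to a $k$-junta. With probability at least $0.99$, a no function is $(\frac12-\varepsilon)$-far from every $k'$-junta.*

*Proof.* **Yes case.** Let $Y$ be the set of $i\in[n]$ on which all $r$ masks vanish. By Lemma 13, $\mathbb E[n-|Y|]\le nrL/(16G)\le k/200$. So $n-|Y|\le k/2$ with probability at least $0.99$.

In that case, the function $g$ obtained from $f$ by setting $x_Y=0$ is a $k$-junta. With probability at least $1-2\eta$ we have $t_a=h_a$ for all $a\le r$ and $t_{r+1}=0$. Thus $\kappa(z)\ge1-2\eta$ for every $z\subseteq Y$, and the corresponding entries of $K$ are at least $1-3\eta$. Since $\arccos(\rho)/\pi\le\sqrt{(1-\rho)/2}$, the expected distance from $f$ to $g$ is at most $\sqrt{3\eta/2}\le\varepsilon/100$. Apply Markov's inequality.

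**No case.** Fix the keys and a set $U$ of at most $k'$ variables. At least $k'$ of the $x$-variables lie outside $U$. Since $t_{r+1}\ge1$, every entry of $K$ is between $0$ and $e^{-\theta_{r+1}|x\oplus x'|}$.

The quantity $\|f_U\|_2^2$ is the mean product of the values of $f$ at two points that agree on $U$ and are independent elsewhere. Using $\frac2\pi\arcsin\rho\le\rho$ on $[0,1]$, and then (5),
$$\mathbb E\|f_U\|_2^2\le\Big(\frac{1+e^{-\theta_{r+1}}}2\Big)^{k'}\le e^{-\theta_{r+1}k'/4}\le\eta.$$

The $2^m$ functions $f(y,\cdot)$ are independent, and changing one of them changes $\|f_U\|_2^2$ by at most $4\cdot2^{-m}$. By McDiarmid's inequality, $\|f_U\|_2^2\le2\eta$ except with probability $\exp(-\eta^22^m/8)$. This is at most $0.01\cdot2^{-3k'}$ when $C$ is large. A union bound gives $\mathbb E|f_U|\le\sqrt{2\eta}\le\varepsilon$ for all such $U$. ∎

### 6.4 Each round reveals one key

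Let $K^{\mathrm{no}}$ be the kernel with $b=1$. For $1\le a\le r$, let $K^{(a)}$ be the kernel with $b=0$ and with $h_{a+1},\dots,h_r$ replaced by zero. Thus $K^{(a)}$ depends only on $h_1,\dots,h_a$, and $K^{(r)}$ is the yes kernel. Put $\tau=r2^{-L/2}$.

**Lemma 15.** *If $z=x\oplus x'$ does not escape $h_a$, then $K^{\mathrm{no}}$ and $K^{(a)}$ differ by at most $\tau$ at $((y,x),(y',x'))$.*

*Proof.* Suppose first that $|z|\ge Z_a$. Since $t_a\ge h_a$ and $z$ does not escape,
$$\kappa_a(z)\le\exp\big(-\theta_aL|z|/(256G)\big)\le e^{-L}.$$
Both kernels contain this factor, so both entries lie in $[0,e^{-L}]$.

Now suppose $|z|<Z_a$. For $a<j\le r$ we have $\kappa_j(z)=\mathbb E\,e^{-\langle t_j,v\rangle}$ for a vector $v\ge0$ with
$$\|v\|_1=\theta_jJ|z|\le\theta_jJZ_{j-1}=256GJ/\varrho\le\gamma/(700L^3).$$
By Lemma 12, replacing $h_j$ by zero changes $\kappa_j(z)$ by at most $2^{-L/2}$.

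At the last level, $t_{r+1}\le4L^2/\eta$, so $\theta_{r+1}t_{r+1}|z|\le L/6$. By Lemma 9 and (3), changing $b$ changes $\kappa_{r+1}(z)$ by at most $2^{-L}$. All factors lie in $[0,1]$ and at most $r$ of them change, which gives the bound. ∎

The next lemma turns closeness of entries into closeness of transcripts.

**Lemma 16.** *Let $K,K'\succeq\eta I$ be kernels on a finite set, and suppose $q\tau/\eta\le1/2$. Let a deterministic adaptive algorithm query a centered Gaussian process at $q$ distinct points. The total variation distance between its answer vectors under $K$ and under $K'$ is at most*
$$\Pr_K\big[|K-K'|>\tau\text{ at some pair of queried points}\big]+2q^2\tau/\eta.$$

*Proof.* An answer vector $g\in\mathbb R^q$ determines the sequence $Q$ of queries. Multiplying the conditional densities shows that the density $p(g)$ under $K$ is the $N(0,K_Q)$ density at $g$. The same holds for $p'(g)$ under $K'$. The quantity $g^\top K_Q^{-1}g$ is the sum of the squares of the $q$ standardized conditional residuals, so its expectation under $K$ is $q$.

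Suppose all entries on $Q$ differ by at most $\tau$, and put $\beta=q\tau/\eta$. Then $(1-\beta)K_Q\preceq K'_Q\preceq(1+\beta)K_Q$, and so
$$\ln\frac{p'(g)}{p(g)}\ge-\frac{q\beta}2-\beta\,g^\top K_Q^{-1}g.$$
The total variation distance equals $\mathbb E_K(1-p'/p)_+$. The claim follows from $1-e^{-x}\le x$. ∎

### 6.5 Proof of Theorem 3

Consider an $r$-round tester making at most $2^{L/2000}$ queries, and fix its coins. Pad it so that every round makes the same number of new queries. The total is then $q\le2^{L/1000}$. We record the real Gaussian values at the queried points, although the tester uses only their signs.

For $1\le a\le r$, consider the joint law of all the keys and the answers in the first $a$ rounds. Let $\Delta_a$ be the total variation distance between this law under $K^{\mathrm{no}}$ and under $K^{(a)}$. Put $\Delta_0=0$.

Let $E_a$ be the event that, for some two points queried in the first $a$ rounds, the difference of their $x$-parts escapes $h_a$. This event is determined by $h_a$ and the answers in the first $a-1$ rounds. Under $K^{(a-1)}$ those answers are independent of $h_a$, and for $a=1$ there are no such answers. By Lemma 13,
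$$\Pr_{K^{\mathrm{no}}}[E_a]\le\Delta_{a-1}+2q^2e^{-L/256}.$$

Apply Lemmas 15 and 16 for each value of the keys, and average. This gives
$$\Delta_a\le\Delta_{a-1}+2q^2e^{-L/256}+2q^2\tau/\eta.$$
Since $L$ is at least a large constant times $\log k'$, the hypothesis of Lemma 16 holds and $\Delta_r\le0.01$.

The kernel $K^{(r)}$ is the yes kernel. So for every choice of coins, the tester's acceptance probabilities on the two distributions differ by at most $0.01$. By Lemma 14, a correct tester accepts a yes function with probability at least $0.65$ and a no function with probability at most $0.35$. Hence every correct tester makes more than $2^{L/2000}=2^{\Omega(\Lambda)}$ queries. ∎
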